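\documentclass[11pt, a4paper]{amsart}
\usepackage{a4wide}
\usepackage{amsmath, amssymb, amsthm, enumerate}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{clm}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Ee}{\mathcal{E}}
\newcommand{\Gg}{\mathcal{G}}
\newcommand{\del}{\partial}
\newcommand{\cp}{\overline{\partial}}
\newcommand{\ddb}{i\partial\overline{\partial}}
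\newcommand{\e}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hM}{\hat M}
\newcommand{\Ka}{K\"ahler}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Potentials and rational curves on LCK manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a trichotomy for compact non-\Ka\ locally conformally \Ka\ manifolds of any dimension. Such a manifold admits an LCK metric with positive potential, or contains a rational curve, or has rigid Lee classes: they form a set with empty interior, and those of rank one have algebraic monodromy. In particular, in dimension at least three, the submanifolds of linear Hopf manifolds are exactly the compact complex manifolds which contain no rational curve and whose set of Lee classes has non-empty interior. The proof fills in the singular end of the \Ka\ cover, without any pseudoconvexity assumption, in such a way that the deck group acts by bimeromorphic maps.
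\end{abstract}

\maketitle

\section{Introduction}

A Hermitian metric on a complex manifold $M$ is locally conformally \Ka\ (LCK) if its pull-back to some covering is conformal to a \Ka\ metric. The deck group then rescales the \Ka\ metric, and the scaling factors are recorded by a class in $H^1(M,\RR)$, the \textit{Lee class}. We only consider the case where $M$ is compact and this class is non-zero. If the scaling factors are the powers of one number $c\in(0,1)$, the metric is said to have \textit{rank one}, and we call $c$ its \textit{multiplier}.

There is a structure theory for one subclass, the LCK manifolds \textit{with positive potential} of Ornea and Verbitsky \cite{ov10}. In dimension at least three, a cyclic covering of such a manifold becomes a Stein space after adding one point, and the manifold embeds in a Hopf manifold. One therefore wants to know when a potential exists. The usual criteria rely on symmetry: a circle action in \cite{ov12} and \cite{i19}, a toric structure in \cite{i20}. In this last paper Istrati proves that toric LCK metrics have a positive potential, and points out that without symmetry the question is poorly understood. By Goto \cite{go14}, particular metrics can fail to have a potential even on a Hopf manifold.

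At the level of the manifold, two obstructions are evident. A manifold with positive potential contains no rational curve, and its set of Lee classes has non-empty interior (Remark~\ref{obstr}). The first obstruction rules out blow-ups and Kato manifolds \cite{br}, \cite{iop}. The second rules out Inoue surfaces and Oeljeklaus--Toma manifolds \cite{ad}, \cite{ot}, \cite{io}. Ornea, Verbitsky and Vuletescu \cite{ovv24} observed that all the examples known to them have a potential, or contain a rational curve, or are ``of Inoue type''. For surfaces this is explained by the classification, together with the global spherical shell conjecture, a proof of which was announced in \cite{gss}. In higher dimension it has remained, to our knowledge, an observation about examples. Structure theorems are known under extra hypotheses such as algebraic codimension one \cite{ovv26}. Results valid for all LCK manifolds, such as the positivity theorem of \cite{psy}, produce neither curves nor holomorphic functions.

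The first goal of this paper is to show that, in every dimension, these two obstructions are the only ones. We prove (Theorem~\ref{tri}) that \textit{a compact non-\Ka\ LCK manifold admits an LCK metric with positive potential, or contains a rational curve, or has a set of Lee classes with empty interior}. In the last case each rational line of $H^1(M,\RR)$ contains only finitely many Lee classes, and their multipliers are algebraic numbers, as they are for Inoue surfaces. Thus, in the absence of rational curves, a single LCK metric of rank one with transcendental multiplier forces a manifold of dimension at least three to embed in a Hopf manifold (Corollary~\ref{hopf}).

We do not classify the manifolds of the third kind. In particular, we do not prove that they are of Inoue type in the sense of \cite{ovv24}, and our finiteness statement concerns only Lee classes of rank one.

The second result (Theorem~\ref{fill}), from which the first is deduced, holds whether or not there are rational curves. The \Ka\ cover of an LCK metric of rank one has a large end and a small, singular end. We show that, unless the multiplier lies in a finite set of algebraic numbers, the small end can be replaced by a compact piece. The result is a complex manifold $Y$ with a positive line bundle, on which the deck group acts by bimeromorphic automorphisms. The two known models for $Y$ are a resolution of the Stein completion of \cite{ov10}, and the cover of a Kato manifold, cut along a spherical shell and closed up with a ball. Both constructions start from a strictly pseudoconvex hypersurface, and no such hypersurface is available to us.

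Instead, we round off the \Ka\ class to an integral class, and obtain a line bundle which is positive at the large end and almost trivial at the small end. This step uses the Fourier--Laplace method of Taubes for periodic ends \cite{ta}, and peak sections as in Tian \cite{ti} and Donaldson \cite{do}. The sections map the small end to a set of finite volume in projective space, whose closure is analytic by a theorem of King \cite{ki}. This is in the spirit of the compactification theorems of Siu--Yau \cite{sy} and Mok--Zhong \cite{mz}. Wente's inequality then allows us to extend line bundles to $Y$, and a finiteness argument shows that no compact curve of $Y$ can run into the small end. Hence the rational curves arising from indeterminacies of deck transformations give rational curves in $M$. When $M$ has none, the small end can be contracted to a point.

Section~\ref{SecDef} contains the definitions and the results which we quote. The line bundle is constructed in Section~\ref{SecBundle}, and the manifold $Y$ in Section~\ref{SecFill}. The trichotomy is proved in Section~\ref{SecPot}.

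\subsection*{Notation}
$M$ is a compact connected complex manifold of complex dimension $n\geq 2$. We write $\Omega$ for an LCK form and for its pull-back to the minimal cover $\hM$, and $\omega=\rho\,\Omega$ for the \Ka\ form of $\hM$. For a form $\psi$ on an open subset of $\hM$, the notation $\psi=O(\rho^s)$ means that $\rho^{-s}\psi$ and each of its covariant derivatives are bounded with respect to $\Omega$. The curvature form of a unitary connection $\nabla$ on a line bundle is $i\nabla^2$, and $\omega_{FS}$ is the curvature form of $\Oo(1)$ on projective space. A rational curve is the image of a non-constant holomorphic map from $\PP^1$. The letter $C$ denotes constants which may change from line to line.

\section{LCK structures and their Lee classes}\label{SecDef}

A general reference for this section is \cite{ovbook}.

\begin{definition}
A positive $(1,1)$-form $\Omega$ on $M$ is \textit{LCK} if $d\Omega=\theta\wedge\Omega$ for a closed one-form $\theta$. It is \textit{strict} if $\theta$ is not exact. A \textit{Lee class} of $M$ is the class $[\theta]\in H^1(M,\RR)$ of some strict LCK form.
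\end{definition}

The \textit{minimal cover} $\hM$ is the smallest connected covering on which $\theta$ is exact. On $\hM$ we write $\theta=-d\log\rho$. Then $\omega=\rho\,\Omega$ is a \Ka\ form, and every deck transformation multiplies $\rho$ and $\omega$ by the same constant.

\begin{definition}
The form $\Omega$ has a \textit{positive potential} if $\omega=\ddb(\rho f)$ for a smooth function $f>0$ on $M$.
\end{definition}

Conversely, let $F>0$ be a smooth strictly plurisubharmonic function on a Galois covering of $M$, which the deck transformations multiply by constants. Then $F^{-1}\ddb F$ is an LCK form with positive potential.

\begin{remark}\label{obstr}
Suppose that $\Omega$ has a positive potential. A rational curve in $M$ would lift to $\hM$, which carries a strictly plurisubharmonic function, so there is none. Moreover, $\rho^{-1}\ddb(\rho f)$ depends only on $f$ and $\theta$, and stays positive when $\theta$ is replaced by a nearby closed form. Hence $[\theta]$ is an interior point of the set of Lee classes.
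\end{remark}

\subsection{Lee classes of rank one}
A Lee class has \textit{rank one} if it is a real multiple of a rational class. The deck group of $\hM$ is then infinite cyclic. We denote by $\gamma$ the generator for which
\begin{equation*}
\gamma^*\rho=c\rho,\qquad \gamma^*\omega=c\,\omega,\qquad 0<c<1,
\end{equation*}
and call $c$ the \textit{multiplier}. The function $\rho:\hM\to(0,\infty)$ is proper. We refer to $\rho\to 0$ as the \textit{small end} and to $\rho\to\infty$ as the \textit{large end}.

\begin{definition}
A Lee class of rank one is \textit{resonant} if its multiplier is an eigenvalue of $\gamma^*$ on the compactly supported cohomology $H^3_c(\hM,\RR)$. An LCK metric is \textit{non-resonant} if its Lee class has rank one and is not resonant.
\end{definition}

\begin{lemma}\label{series}
A rational line in $H^1(M,\RR)$ contains finitely many resonant Lee classes, and their multipliers are algebraic. For a non-resonant metric, there is a closed real two-form $b$ on $\hM$, with compact support, such that
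\begin{equation}\label{poinc}
\omega=\sum_{j\in\ZZ}c^{-j}(\gamma^j)^*b.
\end{equation}
\end{lemma}

\begin{proof}
The non-zero classes of a rational line have the same minimal cover, and each of them is determined by the pair $(\gamma,c)$. Lifting a triangulation of $M$, we see that $H^3_c(\hM,\QQ)$ is a finitely generated module over $\QQ[T^{\pm1}]$, where $T=\gamma^*$. It is the sum of a free module and of a finite-dimensional one, and only the latter contributes eigenvalues. This proves the first assertion.

For a compactly supported form $\psi$, put $S\psi=\sum_j c^{-j}(\gamma^j)^*\psi$. The operator $\gamma^*-c$ is injective on compactly supported forms, and $S\circ(\gamma^*-c)=0$. If $S\psi=0$, then $\psi'=\sum_{j<0}c^{-j-1}(\gamma^j)^*\psi$ has compact support and $(\gamma^*-c)\psi'=\psi$.

Take a compactly supported function $\chi$ with $\sum_j\chi\circ\gamma^j=1$, so that $S(\chi\omega)=\omega$. Then $S\,d(\chi\omega)=0$, so $d(\chi\omega)=(\gamma^*-c)\psi'$, where $\psi'$ is closed and has compact support. By non-resonance, $\psi'=d\psi''$ with $\psi''$ of compact support. We take $b=\chi\omega-(\gamma^*-c)\psi''$.
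\end{proof}

\subsection{Results from complex analysis}
Besides resolution of singularities and standard $L^2$ theory, we will use the following results.

\begin{fact}[King \cite{ki}]\label{King}
A closed, positive, locally rectifiable current of bidimension $(n,n)$ on a complex manifold is a locally finite sum $\sum m_Z[Z]$, where the $Z$ are irreducible analytic subsets of dimension $n$ and the $m_Z$ are positive integers.
\end{fact}

\begin{fact}[Wente \cite{we}, {\cite[Lemma~A.1]{bc}}]\label{Wente}
Let $\Delta$ be a disc in $\CC$ and $f,g\in W^{1,2}(\Delta,\RR)$. There is $w\in W^{1,2}_0(\Delta)$ with $2\ddb w=df\wedge dg$ and $\|w\|_{L^\infty}\leq C\|df\|_{L^2}\|dg\|_{L^2}$, for a universal constant $C$.
\end{fact}

\begin{fact}[Grauert {\cite[\S3]{gr}}]\label{Grauert}
Let $Y$ be a complex manifold.
\begin{enumerate}[(a)]
\item If $N$ is a positive line bundle on $Y$, then every compact complex subspace of $Y$ is projective and $N$ is ample on it.
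\item If $G$ is an effective divisor with compact support $K$ and $\Oo(-G)|_K$ is ample, then $K$ can be contracted to finitely many points of a complex space.
\end{enumerate}
\end{fact}

\begin{fact}[Fujita, Mumford; see {\cite[Theorems~1.4.35 and~1.8.5]{la}}]\label{Fujita}
Let $N$ be an ample line bundle on a projective scheme. There is $l>0$ such that $N^l\otimes F$ is globally generated for every nef line bundle $F$.
\end{fact}

\begin{fact}[Hironaka \cite{hi}]\label{Hironaka}
Let $\Gamma\to Y$ be a proper modification of a complex manifold $Y$. Any two points of a fibre are joined by a chain of rational curves in that fibre.
\end{fact}

Indeed, locally over $Y$ the modification is dominated by a finite sequence of blow-ups with smooth centres. Each of these has projective spaces as fibres, and rational curves lift through it.

\section{A line bundle on the minimal cover}\label{SecBundle}

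In this section and the next one we fix a non-resonant LCK metric on $M$, and a form $b$ as in \eqref{poinc}. Our aim here is the following statement.

\begin{proposition}\label{bundle}
There exist constants $\delta\in(0,1)$ and $\eps_0,R_0>0$, a closed real two-form $\beta$ on $\hM$, and a Hermitian holomorphic line bundle $L\to\hM$ with holomorphic sections $\sigma_0,\dots,\sigma_{2n+1}$, such that:
\begin{enumerate}[(a)]
\item $\gamma^*\beta=c^\delta\beta$ and $\beta^{1,1}>0$, so that $\beta^{1,1}$ is comparable to $\rho^\delta\Omega$;
\item over $\{\rho<\eps_0\}$, the bundle $L$ has a smooth unitary frame in which the Chern connection is $d+iA$, with $A=O(\rho^\delta)$;
\item $|\sigma_i|\to 0$ as $\rho\to 0$;
\item $\Phi_0=[\sigma_0:\dots:\sigma_{2n+1}]$ is defined on $\{\rho>R_0\}$, and is an injective immersion there.
\end{enumerate}
\end{proposition}

For $t\in\CC$, let $\Ee^{p,q}_t$ be the space of smooth $(p,q)$-forms $\psi$ on $\hM$ with $\gamma^*\psi=c^t\psi$. These are the forms on $M$ with values in a flat line bundle. We need an auxiliary vanishing result, which for manifolds with potential is contained in \cite{ovv18}.

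\begin{lemma}\label{vanish}
The complex $(\Ee_t^{0,\bullet},\cp)$ is exact for all $t$ outside a discrete subset of $\CC$.
\end{lemma}

\begin{proof}
The statement does not depend on the choice of $\Omega$ in its conformal class, so we may assume that $\ddb\Omega^{n-1}=0$ \cite{ga}. As $\Omega^{n-1}=\rho^{1-n}\omega^{n-1}$, this gives
\begin{equation*}
\int_M\ddb\log\rho\wedge\Omega^{n-1}=(n-1)\int_M i\del\log\rho\wedge\cp\log\rho\wedge\Omega^{n-1}>0.
\end{equation*}
Let $t$ be real and let $0\neq\psi\in\Ee_t^{q,0}$ be holomorphic. The function $w=\log|\psi|^2_\Omega-2t\log\rho$ descends to $M$, and $\ddb w+2t\,\ddb\log\rho\geq -C\Omega$ as currents, where $C$ depends only on $\Omega$. Integrating against $\Omega^{n-1}$ gives a lower bound for $t$. By Grauert's semicontinuity theorem, the set of $t\in\CC$ for which $\Ee_t^{q,0}$ contains a non-zero holomorphic form is analytic. It is not all of $\CC$, so it is discrete.

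The Laplacian $\Box=\cp\,\cp^*+\cp^*\cp$ of $\omega$ maps $\Ee_t^{0,q}$ to $\Ee_{t-1}^{0,q}$. Suppose that $2\Re t=q+1-n$ and that $\psi\in\Ee_t^{0,q}$ satisfies $\Box\psi=0$. Since $\omega$ is \Ka, we have $(dd^*+d^*d)\psi=0$. On $k$-forms, the Hodge star of $\omega$ satisfies $\gamma^*\circ *=c^{n-k}*\circ\,\gamma^*$. Therefore the forms $\overline\psi\wedge *d\psi$ and $d^*\psi\wedge *\overline\psi$ descend to $M$. Integration by parts on $M$ gives $\int_M(|d\psi|_\omega^2+|d^*\psi|_\omega^2)\,\omega^n=0$. In particular $\overline\psi\in\Ee^{q,0}_{\bar t}$ is holomorphic. By the first paragraph, $\Box$ is thus injective on $\Ee^{0,q}_t$ for some $t$.

The operators $\rho^{1-t}\Box\rho^t$ form a holomorphic family of elliptic operators of index zero on $M$. By the analytic Fredholm theorem, for $t$ outside a discrete set the map $\Box:\Ee^{0,q}_{t+1}\to\Ee_t^{0,q}$ is bijective for every $q$. For such $t$, write a $\cp$-closed $\psi\in\Ee_t^{0,q}$ as $\Box\psi'$. Then $\Box\cp\psi'=0$, so $\cp\psi'=0$ and $\psi=\cp(\cp^*\psi')$.
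\end{proof}

\begin{proof}[\textbf{Proof of Proposition~\ref{bundle}}]
\textit{Step 1: the weight $\delta$.} Put $\beta=\sum_j c^{-j\delta}(\gamma^j)^*b$. For $\delta=1$ this is $\omega$, so (a) holds for all $\delta$ close to $1$. We choose such a $\delta<1$ for which the line $\Re t=\delta$ avoids the discrete set of Lemma~\ref{vanish}.

Let $\|\psi\|_\delta^2=\int_{\hM}|\psi|^2_\Omega\,\rho^{-2\delta}\Omega^n$, and let $\cp^*_\delta$ be the corresponding formal adjoint of $\cp$. We claim that every compactly supported $(0,q)$-form satisfies
\begin{equation}\label{cyl}
\|\psi\|_\delta^2\leq C\big(\|\cp\psi\|_\delta^2+\|\cp_\delta^*\psi\|_\delta^2\big).
\end{equation}
For $\Re t=\delta$, set $\psi_t=\sum_jc^{-jt}(\gamma^j)^*\psi\in\Ee_t^{0,q}$. This transform depends only on the point $c^t$ of a circle, and it commutes with $\cp$ and $\cp^*_\delta$. By Parseval's formula, $\|\psi\|^2_\delta$ is the mean value over the circle of $\int_M|\psi_t|_\Omega^2\,\rho^{-2\delta}\Omega^n$. Lemma~\ref{vanish} and Hodge theory on $M$ give the analogue of \eqref{cyl} on each $\Ee_t^{0,q}$, and the constant is uniform because the circle is compact. This proves \eqref{cyl}.

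\smallskip
\textit{Step 2: the line bundle.} Classes in $H^2_c(\hM,\ZZ)$ are Chern classes of line bundles trivialised outside a compact set. We can therefore write $b=\sum_{i=1}^mx_ib_i+d\lambda$. Here $x_i\in\RR$, the form $\lambda$ has compact support, and $b_i$ is the curvature form of a Hermitian line bundle with connection $B_i$, which is trivialised together with its connection outside a compact set. Consider the locally finite tensor product
\begin{equation*}
L=\bigotimes_{j\geq 0}\bigotimes_{i=1}^m\big((\gamma^j)^*B_i\big)^{\otimes\lfloor c^{-j}x_i\rfloor},
\end{equation*}
and add $-i\sum_{j\geq0}c^{-j}(\gamma^j)^*\lambda$ to its connection. The resulting connection $\nabla$ is trivial on some set $\{\rho<\eps_0\}$. By \eqref{poinc}, its curvature form $\xi$ equals $\omega+O(1)$ near the large end.

Thus $\xi^{0,2}$ is $\cp$-closed, $\xi^{0,2}=O(\rho^\delta)$, and $\|\xi^{0,2}\|_\delta<\infty$. Since $\Omega$ is complete, \eqref{cyl} yields a $(0,1)$-form $a$ with $\cp a=\xi^{0,2}$, $\cp^*_\delta a=0$ and $\|a\|_\delta<\infty$. Elliptic estimates on balls of fixed $\Omega$-radius give $a=O(\rho^\delta)$. Put $A=a+\overline a$. The connection $\nabla+iA$ has curvature form $\Theta=\xi-dA$ of type $(1,1)$, so it is the Chern connection of a holomorphic structure on $L$. Property (b) holds, and
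\begin{equation}\label{large}
\Theta=\omega+O(\rho^\delta)\quad\text{near the large end.}
\end{equation}

\smallskip
\textit{Step 3: a closed range property.} Choose a Hermitian metric on $\hM$ equal to $\Omega$ on $\{\rho\leq1\}$ and to $\omega$ on $\{\rho\geq2\}$. It is complete. Choose also a positive weight equal to $\rho^{-2\delta}$ and to $1$ on these two sets respectively. We use the resulting $L^2$ norms for $L$-valued forms.

A compactly supported $L$-valued $(0,1)$-form satisfies $\|\psi\|^2\leq C(\|\cp\psi\|^2+\|\cp^*\psi\|^2)$ if its support is close enough to one of the two ends. At the small end this follows from \eqref{cyl}, since $A\to 0$. At the large end it follows from the Bochner--Kodaira inequality, since $\Theta+\mathrm{Ric}(\omega)\geq\omega/2$ there, by \eqref{large} and the $\gamma$-invariance of $\mathrm{Ric}(\omega)$. Using a partition of unity, we find a compact set $Q$ such that
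\begin{equation*}
\|\psi\|^2\leq C\big(\|\cp\psi\|^2+\|\cp^*\psi\|^2+\|\psi\|^2_{L^2(Q)}\big)
\end{equation*}
for all compactly supported $\psi$. By completeness this holds on the common domain of $\cp$ and $\cp^*$. By ellipticity, Rellich's lemma and \cite[Theorems~1.1.2 and~1.1.3]{ho}, the operator $\cp$ on $L^2$ sections of $L$ has closed range.

Let $H$ be the Hilbert space of holomorphic $L^2$ sections. We have shown that for every smooth section $s$ with compact support,
\begin{equation}\label{approx}
\text{there is }\sigma\in H\text{ with }\|s-\sigma\|\leq C\|\cp s\|.
\end{equation}
By (b) and local elliptic estimates, each $\sigma\in H$ is bounded by a multiple of $\rho^\delta$ near the small end. So (c) holds for all elements of $H$.

\smallskip
\textit{Step 4: peak sections.} Let $x_l\in\hM$ with $\rho(x_l)\to\infty$. Move $x_l$ into a fixed compact set by a power of $\gamma$, and rescale a holomorphic chart. By \eqref{large}, we obtain holomorphic charts centred at $x_l$, on balls of radii tending to infinity, in which $\omega$ and $\Theta$ converge to $\ddb|z|^2$ smoothly on compact sets. Hence there are holomorphic frames $e_l$ with $|e_l|^2\to\e^{-|z|^2}$ in the same sense.

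Cut off the sections $e_l,z_1e_l,\dots,z_ne_l$ at radii which tend to infinity slowly enough, so that their images under $\cp$ tend to zero in $L^2$. By \eqref{approx} we get $\sigma_{l,0},\dots,\sigma_{l,n}\in H$ whose $L^2$ distances to these cut-off sections tend to zero. In particular $|\sigma_{l,0}(x_l)|\to1$, and $\sigma_{l,i}/\sigma_{l,0}\to z_i$ on compact sets.

It follows that, for large $l$, the space $H$ has no base point at $x_l$ and separates tangent vectors there. It also separates $x_l$ from any $y_l\neq x_l$ at bounded $\omega$-distance. If instead $\rho(y_l)\to\infty$ and the distance from $x_l$ to $y_l$ tends to infinity, then $|\sigma_{l,0}(y_l)|\to 0$ by the mean value inequality. The same is true with $x_l$ and $y_l$ exchanged, so $H$ again separates the two points for large $l$.

As the sequences were arbitrary, there is $R_0$ such that $H$ has no base points and separates points and tangent vectors on $\{\rho> R_0\}$. For a compact subset of this set, the elements of $H^{2n+2}$ which define an injective immersion on it form an open set. This open set is dense, by the usual generic projection argument. Baire's theorem now gives (d).
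\end{proof}

\section{Filling the minimal cover}\label{SecFill}

This section is devoted to the following result.

\begin{theorem}\label{fill}
Let $\hM$ be the minimal cover of a non-resonant LCK metric on $M$. There exist a complex manifold $Y$ carrying a positive line bundle, a nowhere dense analytic subset $E\subset\hM$ on which $\rho$ is bounded, and a holomorphic open embedding $\iota:\hM\setminus E\to Y$ with dense image, such that:
\begin{enumerate}[(a)]
\item the sets $Y_s=Y\setminus\iota(\{\rho>s\}\setminus E)$ are compact, and every compact subset of $Y$ lies in one of them;
\item for every $k\in\ZZ$, the map $\iota\gamma^k\iota^{-1}$ extends to a bimeromorphic automorphism $g_k$ of $Y$. That is, the closure $\Gamma_k\subset Y\times Y$ of its graph is analytic, and both projections $\Gamma_k\to Y$ are proper modifications.
\end{enumerate}
\end{theorem}

\subsection{Tame forms}
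We first show that neither the small end nor the base locus of our sections contributes a boundary term to Stokes' formula.

\begin{definition}
Let $V\subset\hM$ be a dense open set containing a neighbourhood of the large end. A smooth $(1,1)$-form $\alpha\geq0$ on $V$ is \textit{tame} if there is a smooth function $u:V\to\RR$ such that, for every $s>0$:
\begin{enumerate}[(i)]
\item the sets $\{x\in V\mid \rho(x)\leq s,\ u(x)\geq -\lambda\}$, $\lambda\in\RR$, are compact;
\item $\alpha\leq\ddb u+C_s\rho^\delta\Omega$ on $V\cap\{\rho\leq s\}$, for some constant $C_s$.
\end{enumerate}
\end{definition}

Pull-backs of tame forms by powers of $\gamma$ are tame. So is the sum of two tame forms, on the intersection of their domains.

\begin{lemma}\label{parab}
Let $\alpha$ be tame on $V$. Let $s$ be a regular value of $\rho$ with $\{\rho=s\}\subset V$, and put $W=V\cap\{\rho\leq s\}$. Let $E$ be a nowhere dense analytic subset of $V$ disjoint from $\{\rho=s\}$. Then the metric $\eta=\alpha+\rho^\delta\Omega$ has finite volume on $W$. Moreover, there are smooth functions $\zeta_l:W\to[0,1]$, with compact support disjoint from $E$ and equal to $1$ near $\{\rho=s\}$, such that
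\begin{equation*}
\zeta_l\to1\ \text{ almost everywhere},\qquad \int_W|d\zeta_l|_\eta^2\,\eta^n\to0.
\end{equation*}
\end{lemma}

\begin{proof}
After multiplying $\beta$ by a constant, we may assume that $\beta^{1,1}+\ddb u\geq\eta$ on $W$. Let $\chi$ be a smooth convex function which is constant on $(-\infty,-1]$, equal to the identity on $[1,\infty)$, and has $\chi''>0$ on $(-1,1)$. The function $u_\lambda=\chi(u+\lambda)-\lambda$ extends smoothly to $\{\rho\leq s\}$, and is constant outside a compact set. For large $\lambda$ it equals $u$ near $\{\rho=s\}$. As $\beta$ is closed and $\beta^n$ is integrable near the small end, Stokes' formula shows that
\begin{equation*}
I=\int_{\{\rho\leq s\}}(\beta+\ddb u_\lambda)^n
\end{equation*}
is finite and independent of $\lambda$, for $\lambda$ large.

The form $\psi_\lambda=\beta^{1,1}+\ddb u_\lambda$ is semipositive, and on $W$ we have
\begin{equation*}
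\psi_\lambda\geq\chi'(u+\lambda)\,\eta+\chi''(u+\lambda)\,i\del u\wedge\cp u.
\end{equation*}
The integrand of $I$ is the sum of $\psi_\lambda^n$ and of positive multiples of the forms $(\beta^{2,0})^k\wedge\overline{(\beta^{2,0})^k}\wedge\psi_\lambda^{n-2k}$, $k\geq1$, which are non-negative. Hence $\int\psi_\lambda^n\leq I$. Letting $\lambda\to\infty$ gives $\int_W\eta^n\leq I$. We also get
\begin{equation*}
\int_{W\cap\{|u+\lambda|\leq1/2\}}|du|^2_\eta\,\eta^n\leq C,
\end{equation*}
with $C$ independent of $\lambda$.

Take a smooth $\zeta:\RR\to[0,1]$ equal to $0$ on $(-\infty,-2]$ and to $1$ on $[-1,\infty)$. The function $\zeta(u/l)$ has compact support in $W$, and its energy is at most $C/l$. Near this support $\eta$ is a smooth metric. The set $E$ has locally finite $(2n-2)$-dimensional measure, hence zero capacity \cite[\S4.7]{eg}. We obtain $\zeta_l$ by multiplying $\zeta(u/l)$ by a cut-off function of small energy which vanishes near $E$.
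\end{proof}

\begin{corollary}\label{chain}
Let $f$ be a holomorphic map from $V$ to a Hermitian manifold, which is an immersion outside a nowhere dense analytic set. Suppose that the pull-back of the Hermitian form is tame, and let $s$ and $W$ be as above. Then, outside $f(\{\rho=s\})$, the closure of $f(W)$ is analytic of pure dimension $n$, and $f_*[W]=\sum m_Z[Z]$, where $Z$ runs over its irreducible components. Almost every point of $Z$ has exactly $m_Z$ preimages in $W$, and $f$ is an immersion at each of them.
\end{corollary}

\begin{proof}
The current $f_*[W]$ is positive and has finite mass. It is therefore rectifiable, its multiplicity is the number of preimages, and its support is the closure of $f(W)$. Let $\tau$ be a test form of degree $2n-1$ supported away from $f(\{\rho=s\})$. Then $f^*\tau$ and $f^*d\tau$ are bounded with respect to $\eta$, so the Cauchy--Schwarz inequality gives
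\begin{equation*}
\int_Wf^*d\tau=\lim_l\int_W\zeta_l\,f^*d\tau=-\lim_l\int_Wd\zeta_l\wedge f^*\tau=0.
\end{equation*}
We conclude by Fact~\ref{King} and the area formula.
\end{proof}

\subsection{Construction of the filling}

\begin{proof}[\textbf{Proof of Theorem~\ref{fill}}]
Fix regular values $R<R'<s_1<s_2$ of $\rho$, larger than $R_0$. For an integer $k_1\geq0$ to be chosen, let
\begin{equation*}
\Phi=(\Phi_0,\Phi_0\circ\gamma^{-k_1}).
\end{equation*}
Through the Segre embedding, $\Phi$ is the map to a projective space $\PP$ defined by the sections $\sigma_{ij}=\sigma_i\otimes(\gamma^{-k_1})^*\sigma_j$ of $L'=L\otimes(\gamma^{-k_1})^*L$. Let $B$ be their common zero set. Let $E\supset B$ be the analytic set where $\Phi$ is not defined or is not an immersion. Like $\Phi_0$, the map $\Phi$ is an injective immersion on $\{\rho>R_0\}$.

On $\hM\setminus B$, the form $\Phi^*\omega_{FS}$ is the sum of $\ddb\log\sum|\sigma_{ij}|^2$ and of the curvature form of $L'$. It is tame by Proposition~\ref{bundle}(b),(c), and so is $\Phi_0^*\omega_{FS}$. Hence Corollary~\ref{chain} applies to both maps.

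\smallskip
\textit{Step 1: for large $k_1$, two disjoint non-empty open subsets of $\{\rho<s_1\}\setminus E$ cannot have the same image under $\Phi$.} The compact sets $\Phi_0(\{\rho=s_i\})$, $i=1,2$, are disjoint. So $\PP^{2n+1}$ is the union of two compact sets $Q_i$ with $Q_i\cap\Phi_0(\{\rho=s_i\})=\emptyset$. Let $T_i=\sum m_Z[Z]$ be the chain associated with $\Phi_0$ and $s_i$. Only finitely many of its components $Z$ meet $Q_i$. On each of these, choose a smooth point $p_Z$ of the support of $T_i$ with $m_Z$ preimages in $\{\rho<s_i\}$, all of them points of immersion. Take $k_1$ so large that $\gamma^{-k_1}$ moves all these preimages into $\{\rho>R_0\}$. Then $\Phi$ is defined at the preimages of $p_Z$ and separates them.

Let $T_i'=\sum m_{Z'}[Z']$ be the chain associated with $\Phi$ and $s_i$, restricted to the open set $(\PP^{2n+1}\setminus\Phi_0(\{\rho=s_i\}))\times\PP^{2n+1}$. The first projection is proper and pushes $T'_i$ forward to $T_i$. It maps each $Z'$ onto a component of $T_i$, because $\Phi_0$ is generically an immersion. For a component $Z$ meeting $Q_i$ we thus have
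\begin{equation*}
\sum_{Z'\to Z}m_{Z'}\deg(Z'/Z)=m_Z.
\end{equation*}
Over a neighbourhood of $p_Z$ in $Z$, the support of $T'_i$ has $m_Z$ disjoint sheets. Hence $m_{Z'}=1$ for every $Z'$ lying over $Z$. Since $Q_1\cup Q_2=\PP^{2n+1}$, two open sets with the same image would give such a component with $m_{Z'}\geq2$. This proves the assertion.

\smallskip
\textit{Step 2: a normal filling.} The image of $\Phi$ may cross itself, so we separate its branches. Let $\Gg$ be the set of all irreducible germs of $n$-dimensional analytic subsets of $\PP$, and let $\nu:\Gg\to\PP$ send a germ to its base point. The normalisation of a locally closed analytic set of pure dimension $n$ is the set of its branches, so it is a subset of $\Gg$. Taking these subsets as open charts makes $\Gg$ a normal complex space (not second countable), and $\nu$ a holomorphic map with discrete fibres. The space $\Gg$ is Hausdorff, since two germs with the same base point lie in the normalisation of their union.

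The immersion $\Phi$ lifts to a local biholomorphism $\tilde\Phi:\hM\setminus E\to\Gg$. By Step~1, $\tilde\Phi$ is injective on $\{\rho<s_1\}\setminus E$. For $s\in\{R,R',s_1,s_2\}$, put $S_s=\Phi(\{\rho=s\})$, and let $X_s$ be the closure in $\Gg$ of $\tilde\Phi(\{\rho\leq s\}\setminus E)$. Let $Z_s\subset\PP\setminus S_s$ be the analytic set given by Corollary~\ref{chain}. Its normalisation is open in $\Gg$. It is proper over $\PP\setminus S_s$, hence closed in $\nu^{-1}(\PP\setminus S_s)$, and almost all of its points come from $\{\rho\leq s\}\setminus E$. Therefore
\begin{equation}\label{normal}
X_s\cap\nu^{-1}(\PP\setminus S_s)\ \text{ is the normalisation of }Z_s.
\end{equation}

The sets $S_s$ are pairwise disjoint. Covering $\PP$ by two compact sets which avoid $S_{s_1}$ and $S_{s_2}$ respectively, we see from \eqref{normal} that $X_R\subset X_{s_1}\cap X_{s_2}$ is compact. It is disjoint from the open set $\tilde\Phi(\{R<\rho<s_1\})$, by injectivity. Every point of $X_R$ lies outside $\nu^{-1}(S_R)$ or outside $\nu^{-1}(S_{R'})$, so by \eqref{normal} it is interior to $X_{R'}$. It follows that
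\begin{equation*}
X_R\sqcup\tilde\Phi(\{R<\rho<R'\})=X_{R'}\setminus\tilde\Phi(\{\rho=R'\})
\end{equation*}
is open in $\Gg$.

We glue this open set to $\{\rho>R\}$ along $\{R<\rho<R'\}$. The result is a Hausdorff normal space $X=X_R\sqcup\{\rho>R\}$. It comes with a holomorphic map $\nu:X\to\PP$ with discrete fibres, and with an open embedding $\tilde\Phi:\hM\setminus E\to X$ whose image has full measure, such that $\nu\circ\tilde\Phi=\Phi$. By \eqref{normal} and the universal property of normalisation, $\tilde\Phi$ extends holomorphically to $\hM\setminus B$.

\smallskip
\textit{Step 3: resolution.} The singular locus of $X$ is compact. Let $\mu:Y\to X$ be a resolution by finitely many blow-ups with centres over it. There is an effective divisor $G$ on $Y$, with support $\mu^{-1}(X_{\mathrm{sing}})$, such that $\Oo(-G)$ is $\mu$-ample. We identify $X_{\mathrm{reg}}$ with $Y\setminus G$, and let $\iota$ be the restriction of $\tilde\Phi$ to $\hM\setminus E$. Then (a) holds.

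Put $\phi=\nu\circ\mu$. The bundle $\Oo(-G)$ has metrics of positive curvature over small open subsets of $X$, which we may take to be finite over balls of $\PP$. We patch these metrics by a partition of unity whose functions are locally pulled back from $\PP$. This gives a metric whose curvature is positive on $\ker d\phi$. As $\phi$ is an immersion outside $Y_R$, we may take this metric to be the trivial one outside a compact set. So for large $m$ the line bundle
\begin{equation}\label{N}
N=\phi^*\Oo(m)\otimes\Oo(-G)
\end{equation}
is positive. We denote its curvature form by $\alpha$.

Let $V=\tilde\Phi^{-1}(X_{\mathrm{reg}})$, so that $\hM\setminus E\subset V\subset\hM\setminus B$, and let $s_G$ be the canonical section of $\Oo(G)$. The form $\tilde\Phi^*\alpha$ is tame on $V$, with
\begin{equation*}
u=m\log\sum|\sigma_{ij}|^2+\log|s_G|^2\circ\tilde\Phi.
\end{equation*}
Indeed, $\tilde\Phi^*\alpha-\ddb u$ is $m$ times the curvature form of $L'$. Both terms of $u$ are bounded above on $V\cap\{\rho\leq s\}$. The first tends to $-\infty$ at the small end and along $B$, and the second along $\tilde\Phi^{-1}(X_{\mathrm{sing}})$.

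\smallskip
\textit{Step 4: the deck group.} We apply Corollary~\ref{chain} to the map $(\tilde\Phi,\tilde\Phi\circ\gamma^k):V\cap\gamma^{-k}V\to Y\times Y$, for arbitrarily large $s$. This shows that $\Gamma_k$ is analytic of pure dimension $n$. Its projections are proper, by (a) and because $\gamma^*\rho=c\rho$. Each projection is an isomorphism over a dense open subset of $Y$ whose preimage is dense in $\Gamma_k$. Hence both are modifications.
\end{proof}

\subsection{Extension of line bundles}
We keep the notation of the preceding proof, and from now on we identify $\hM\setminus E$ with its image in $Y$. The complement
\begin{equation*}
P=Y\setminus(\hM\setminus E)
\end{equation*}
is compact and has measure zero. Let $K\subset P$ be the set of limits in $Y$ of sequences $x_l\in\hM\setminus E$ with $\rho(x_l)\to0$. It is compact and non-empty.

\begin{lemma}\label{extend}
Let $O\subset Y$ be open, and let $F$ be a Hermitian holomorphic line bundle on $O\setminus P$. Suppose that $F$ has a smooth unitary frame in which the Chern connection is $d+iA$, with $A=O(\rho^\delta)$. Then $F$ extends to a holomorphic line bundle on $O$ with $c_1=0$, in such a way that its metric is, locally on $O$, bounded above and below by smooth metrics. Holomorphic sections on $O\setminus P$ whose norm is locally bounded on $O$ extend holomorphically to $O$.
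\end{lemma}

\begin{proof}
Apply Lemma~\ref{parab} to $\tilde\Phi^*\alpha$ and $E\cap V$, with $s=R'$. We regard the $\zeta_l$ as smooth functions on $Y$, equal to $0$ near $P$ and to $1$ outside $Y_{R'}$. Call a smooth form on $O\setminus P$ \textit{moderate} if, locally on $O$, it is bounded with respect to $\eta=\alpha+\rho^\delta\Omega$.

Since $\eta$ has finite volume near $P$, moderate forms are locally integrable on $O$, and moderate one-forms are locally square integrable. If $\psi$ is moderate, then $d\zeta_l\wedge\psi\to0$ as currents, by the Cauchy--Schwarz inequality. Consequently, an identity $d\psi=\psi'$ or $\cp\psi=\psi'$ between moderate forms holds on all of $O$ in the sense of currents. In particular, bounded holomorphic functions extend across $P$, the form $\beta$ is a closed current, and $A^{0,1}$ is a $\cp$-closed $L^2_{loc}$ form.

Near a point $y\in O$ we can thus write $A^{0,1}=\cp h$, with $h$ of class $W^{1,2}$ and smooth outside $P$. Then $\e^{-ih}$ is a holomorphic frame of $F$ outside $P$, of norm $\e^{\Im h}$. Two choices of $h$ differ by a holomorphic function. So these frames define an extension of $F$ whose class comes from $H^1(O,\Oo)$, and which therefore has $c_1=0$. It remains to show that $\Im h$ is bounded near $y$.

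We first give $dA$ a Jacobian structure. Let $(x_1,\dots,x_p)$ be a smooth immersion of $M$ into $\RR^p$, let $x_0=1$, and put $v_i=\rho^{\delta/2}x_i$. The forms $\rho^{-\delta/2}dv_i$ descend to $M$ and span its cotangent bundle. Hence
\begin{equation*}
A=\sum_iu_i\,dv_i,\qquad u_i,v_i=O(\rho^{\delta/2}).
\end{equation*}
The functions $u_i,v_i$ and their differentials are moderate, so $u_i,v_i\in W^{1,2}_{loc}(O)$.

Next we choose a family of discs. The functions $1-\zeta_l$ show that $P$ has zero capacity, so its $(2n-1)$-dimensional Hausdorff measure vanishes \cite[\S4.7]{eg}. In a chart centred at $y$, almost every complex line through $y$ then meets $P$ in a set of zero length \cite{sh}. Such a line contains arbitrarily small circles around $y$ which avoid $P$. So there is a small polydisc $\Delta^{n-1}\times\Delta$ centred at $y$ such that $P$ is disjoint from a neighbourhood of $\overline{\Delta^{n-1}}\times\del\Delta$. We write $\Delta_z=\{z\}\times\Delta$.

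Let $\chi\geq 0$ be a cut-off function of the last coordinate, equal to $1$ on $\overline\Delta$, such that $d\chi$ vanishes near $P$. The integral of $\chi\beta$ in the last coordinate is an integrable function of $z\in\Delta^{n-1}$. Its differential is the fibre integral of $d\chi\wedge\beta$, which is smooth and bounded. Hence this function is essentially bounded. On complex curves, $\beta$ restricts to a positive form comparable to $\rho^\delta\Omega$. We infer that, for almost every $z$,
\begin{equation*}
\sum_i\Big(\|du_i\|^2_{L^2(\Delta_z)}+\|dv_i\|^2_{L^2(\Delta_z)}\Big)\leq C\int_{\Delta_z\setminus P}\beta\leq C,
\end{equation*}
with constants independent of $z$.

For almost every $z$, the restrictions of $h$, $u_i$, $v_i$ to $\Delta_z$ are of class $W^{1,2}$ and satisfy $\cp h+\del\overline h=\sum u_i\,dv_i$. Differentiating gives
\begin{equation*}
2\ddb\Im h=\sum_idu_i\wedge dv_i\quad\text{on }\Delta_z.
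\end{equation*}
The boundary values of $\Im h$ on $\del\Delta_z$ are bounded independently of $z$. Fact~\ref{Wente} and the maximum principle now bound $\Im h$ on almost every $\Delta_z$, uniformly in $z$. As $\Im h$ is continuous outside $P$, it is bounded there.
\end{proof}

Put $L_k=(\gamma^k)^*L$. This bundle has a frame as in Lemma~\ref{extend} over $\{\rho<\eps_0c^{-k}\}$. Fix $k_0$ with $\eps_0c^{-k_0}>R$. Lemma~\ref{extend} and Proposition~\ref{bundle}(c),(d) give at once:

\begin{corollary}\label{Lk}
For $k\geq k_0$, the bundle $L_k$ and its sections $(\gamma^k)^*\sigma_i$ extend to $Y$, the metric of $L_k$ is locally comparable to a smooth one, and the extended sections vanish on $K$. Any given compact subset of $Y$ has a neighbourhood on which $c_1(L_k)=0$ for all large $k$. The common zero set $D\subset Y$ of the sections $(\gamma^{k_0})^*\sigma_i$ is a compact analytic set containing $K$.
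\end{corollary}

\section{Potentials and rational curves}\label{SecPot}

We can now state the main result.

\begin{theorem}\label{tri}
Let $M$ be a compact connected complex manifold of dimension $n\geq2$ which admits a strict LCK metric. Then at least one of the following holds:
\begin{enumerate}[(i)]
\item $M$ admits an LCK metric with positive potential;
\item $M$ contains a rational curve;
\item the set of Lee classes of $M$ has empty interior in $H^1(M,\RR)$, it meets each rational line in a finite set, and every Lee class of rank one has an algebraic multiplier.
\end{enumerate}
Case (i) excludes the other two.
\end{theorem}

When $b_1(M)=1$, case (iii) says that $M$ has finitely many Lee classes, all with algebraic multiplier. We will deduce Theorem~\ref{tri} from a statement about a single metric:

\begin{theorem}\label{main}
Suppose that $M$ admits a non-resonant LCK metric, for instance a metric of rank one with transcendental multiplier. If $M$ contains no rational curve, then it admits an LCK metric with positive potential.
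\end{theorem}

\begin{example}
None of the three cases can be omitted. A Hopf manifold satisfies only (i). Its blow-up at a point keeps all its Lee classes (see \cite[\S2.4]{ovv24}), and satisfies only (ii). The LCK Inoue surfaces and the LCK Oeljeklaus--Toma manifolds are covered by domains of $\CC^n$ and have exactly one Lee class \cite{ad}, \cite{ot}, \cite{io}, so they satisfy only (iii). For the Inoue surfaces this class has rank one, so non-resonance cannot be dropped from Theorem~\ref{main}. Finally, by Goto's examples \cite{go14}, the given metric need not itself have a potential.
\end{example}

Until the end of the proof of Theorem~\ref{main}, we fix a non-resonant metric and use the notation of Section~\ref{SecFill}. A compact curve of $Y$ might, a priori, correspond to a punctured curve in $\hM$ which runs into the small end. The next result excludes this.

\begin{proposition}\label{curves}
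Let $\Sigma$ be a compact connected Riemann surface, and let $f:\Sigma\to Y$ be a holomorphic map with $f(t_*)\notin P$ for some $t_*\in\Sigma$. Then there is a holomorphic map $h:\Sigma\to\hM$ which coincides with $f$ near $t_*$.
\end{proposition}

\begin{proof}
Choose $j_0$ such that $\gamma^{-j}f(t_*)$ lies in $\{\rho>R\}\setminus D$ for all $j\geq j_0$. For these $j$, the map $g_{-j}$ is holomorphic near $f(t_*)$. Hence $f_j=g_{-j}\circ f$ is a meromorphic, and so holomorphic, map $\Sigma\to Y$. By analytic continuation from $t_*$, the pair $(f_j,f_{j'})$ takes values in $\Gamma_{j-j'}$.

Let $\Sigma_0$ be the set of $t\in\Sigma$ such that $f_j(t)\in Y_R$ for all $j\geq j_0$. If $f_j(t)\in\{\rho>R\}$, then $f_{j'}=\gamma^{j-j'}f_j$ near $t$ for all $j'\geq j$. The local maps $\gamma^jf_j$ therefore glue to a holomorphic map $h:\Sigma\setminus\Sigma_0\to\hM$, equal to $f$ near $t_*$. We have to show that $\Sigma_0$ is empty.

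Let $t_0\in\Sigma_0$ and $j'\geq j\geq j_0$. The point $(f_j(t_0),f_{j'}(t_0))$ is a limit of pairs $(x,\gamma^{j-j'}x)$ with $\rho(\gamma^{j-j'}x)<2R$, that is, with $\rho(x)<2Rc^{j'-j}$. Letting $j'\to\infty$, we get
\begin{equation}\label{inK}
f_j(t_0)\in K\subset D\qquad\text{for all }j\geq j_0.
\end{equation}
In particular $\Sigma_0\subset f_{j_0}^{-1}(D)$ is finite. By analytic continuation, each $f_j$ coincides with $\gamma^{-j}h$ outside a discrete subset of $\Sigma\setminus\Sigma_0$.

Choose one of the sections $\sigma_i$, call it $\sigma$, which does not vanish at $\gamma^{-j_0}h(t_*)$. For $k\geq\max(k_0,0)$, let $\sigma^{(k)}$ be the extension to $Y$ of $(\gamma^k)^*\sigma$. On a dense subset of $\Sigma$ we have
\begin{equation*}
|\sigma^{(k)}\circ f_{j_0+k}|=|\sigma\circ\gamma^{-j_0}\circ h|,
\end{equation*}
and the right-hand side does not depend on $k$. Since the metric of $L_k$ is locally comparable to a smooth one, the section $f_{j_0+k}^*\sigma^{(k)}$ vanishes at $t_0$ to a finite order $\kappa$ \textit{which is independent of $k$}.

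Let $D'\subset Y$ be the subspace defined by the ideal $\mathcal I_D^{\kappa+1}$. It is a projective scheme on which $N$ is ample, by Fact~\ref{Grauert}(a). By \eqref{inK}, each $f_j$ restricts to a morphism $\tau_j$ from the non-reduced point $(\kappa+1)t_0\subset\Sigma$ to $D'$. Let $l$ be given by Fact~\ref{Fujita} for $D'$ and $N$. As $H^0(D',N^l)$ has finite dimension, there is $j_1$ with the following property:
\begin{equation}\label{noeth}
\text{if }s\in H^0(D',N^l)\text{ and }\tau_j^*s=0\text{ for }j_0\leq j\leq j_1,\text{ then }\tau_j^*s=0\text{ for all }j\geq j_0.
\end{equation}

Now take $k$ so large that $c_1(L_k)=0$ near $D\cup f_{j_0}(\Sigma)\cup\dots\cup f_{j_1}(\Sigma)$. For $j_0\leq j\leq j_1$, the bundle $f_j^*L_k$ has degree zero. Its section $f_j^*\sigma^{(k)}$ vanishes at $t_0$, by \eqref{inK} and Corollary~\ref{Lk}, so it vanishes identically. On the other hand, $L_k^{-1}$ is nef on $D'$. Hence $N^l\otimes L_k^{-1}$ has a section $s'$ on $D'$ which is non-zero at $f_{j_0+k}(t_0)$. Applying \eqref{noeth} to $s=s'\sigma^{(k)}$, we find $\tau_{j_0+k}^*\sigma^{(k)}=0$. This means that $f_{j_0+k}^*\sigma^{(k)}$ vanishes at $t_0$ to order at least $\kappa+1$, a contradiction.
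\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{main}}]
Let $\hM\cup\{o\}$ be the topological space obtained by adding one point at the small end, with $\rho(o)=0$. We prove three claims, and then construct the potential.

\begin{clm}\label{c1}
The inclusion $Y\setminus P\to\hM$ extends to a continuous map $\Psi:Y\to\hM\cup\{o\}$ with $\Psi^{-1}(o)=K$. The restriction $\Psi:Y\setminus K\to\hM$ is holomorphic, proper and surjective.
\end{clm}

Let $y\in Y$. Suppose first that some sequence in $Y\setminus P$ converges to $y$ in $Y$ and to a point $x$ in $\hM$. Choose $j$ with $y'=\gamma^{-j}x\in\{\rho>R\}$. Then $(y,y')\in\Gamma_{-j}$. If the fibre of the first projection $\Gamma_{-j}\to Y$ over $y$ were not a point, Fact~\ref{Hironaka} would give a rational curve in $Y$ through $y'\notin P$. By Proposition~\ref{curves} we would get a rational curve in $\hM$, and hence in $M$. So the fibre is a point, and $g_{-j}$ is holomorphic near $y$. Then $\Psi=\gamma^j\circ g_{-j}$ is a holomorphic extension near $y$, and $y\notin K$.

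If there is no such sequence, then $\rho$ tends to $0$ at $y$, because it is proper on $\hM$ and locally bounded on $Y$. Then $y\in K$, and we put $\Psi(y)=o$. The map $\Psi$ is continuous. It is proper by Theorem~\ref{fill}(a), and it is surjective because its image is dense.

\begin{clm}\label{c2}
A connected compact analytic subset of $Y$ which meets $K$ is contained in $K$.
\end{clm}

We first show that $\hM$ contains no compact curve. Suppose that $\Sigma\subset\hM$ is an irreducible one, and put $a_j=\int_\Sigma(\gamma^j)^*b$. Only finitely many $a_j$ are non-zero. They do not all vanish, since $\sum c^{-j}a_j=\int_\Sigma\omega>0$ by \eqref{poinc}.

For $i\geq0$, the set $\Psi^{-1}(\gamma^i\Sigma)$ is compact and analytic, hence projective. So it contains an irreducible curve $\Sigma_i$ which maps onto $\gamma^i\Sigma$, with some degree $d_i>0$. All the $\Sigma_i$ lie in one compact subset of $Y$. Their classes in $H_2(Y,\RR)$ therefore satisfy a non-trivial finite relation $\sum x_i[\Sigma_i]=0$. By Claim~\ref{c1}, the forms $\Psi^*(\gamma^j)^*b$ extend by zero to smooth closed forms on $Y$. Integrating them, we obtain
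\begin{equation*}
\sum_ix_id_i\,a_{i+j}=0\qquad\text{for all }j\in\ZZ.
\end{equation*}
This says that the product of the non-zero Laurent polynomials $\sum x_id_iT^{-i}$ and $\sum a_jT^j$ vanishes, which is absurd.

Now let $f:\Sigma\to Y$ be a holomorphic map from a compact connected Riemann surface, and suppose that $f(t_*)\notin K$. Near $f(t_*)$ we have $\Psi=\gamma^j\circ g_{-j}$, where $g_{-j}$ is holomorphic with values outside $P$. We apply Proposition~\ref{curves} to $g_{-j}\circ f$. The resulting map $\Sigma\to\hM$ is constant, so $\Psi\circ f$ is constant near $t_*$. Thus the level sets of $\Psi\circ f$ over points of $\hM$ are open and closed, and $\Psi\circ f$ is constant. The claim follows, since any two points of a connected projective set are joined by a chain of curves.

\begin{clm}\label{c3}
Near the small end of $\hM$ there is a smooth strictly plurisubharmonic function $v>0$ which tends to $0$ as $\rho\to0$.
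\end{clm}

By Claim~\ref{c1}, Lemma~\ref{extend} applies to the bundle $L'$ which defines $\Phi$, on a small neighbourhood $O$ of $K$. The extended sections $\sigma_{ij}$ define the holomorphic map $\phi$. Hence they generate an invertible ideal, and
\begin{equation*}
L'\cong\phi^*\Oo(1)\otimes\Oo(G_1)\quad\text{on }O,
\end{equation*}
for an effective divisor $G_1$. Since the metric of $L'$ is locally comparable to a smooth one, the support of $G_1$ is $O\cap(K\cup\Psi^{-1}(B))$. It follows that $K\cup\Psi^{-1}(B)$ is a compact analytic subset of $Y$. We apply Claim~\ref{c2} to its connected components and to those of $G$. After shrinking $O$, we find that the support of $G_1$ is $K$, and that the support of $G|_O$ is contained in $K$.

Thus $G_2=mG_1+G|_O$ is an effective divisor with support $K$. By \eqref{N}, we have $\Oo(-G_2)\cong N\otimes(L')^{-m}$. Since $c_1(L')=0$ on $O$ and ampleness is a numerical property, $\Oo(-G_2)$ is ample on $K$. By Fact~\ref{Grauert}(b), $K$ can be contracted to finitely many points. Pulling back $|z|^2$ from local embeddings at these points, and shrinking $O$ again, we get a continuous function $v\geq 0$ on $O$. It vanishes exactly on $K$, and it is smooth and strictly plurisubharmonic on $O\setminus K$.

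Over a neighbourhood of the small end, the fibres of $\Psi$ are compact analytic subsets of $O\setminus K$, so they are finite. There $\Psi$ is a finite, generically injective map between manifolds, hence an isomorphism. This proves the claim.

\smallskip
It remains to make $v$ equivariant, which we do in the spirit of Brunella's construction on Kato surfaces \cite{br}. Choose $\eps>0$ such that $v$ is defined near $\{\rho\leq\eps\}$. Rescale $v$ so that $v>2$ on $\{\rho=\eps\}$, and regard it as a function on $\{\rho<\eps\}$. Then $\{t\leq v\leq2\}$ is compact for every $t>0$. Put $Q=\{1\leq v\leq2\}$, and choose $p\geq1$ with $\gamma^p(Q)\subset\{v<1\}$. Then choose $t\in(0,1)$ so small that $U=\{t<v<1\}$ contains $\gamma^p(Q)$ and meets every orbit of $\gamma$.

Let $\chi\geq0$ be a smooth function with support in $[t,2]$, such that $\chi'>0$ and $\chi''>0$ on $(t,1]$. Then $w=\chi(v)$ extends by zero to a smooth function on $\hM$ with compact support. Write $\ddb w=\psi_++\psi_-$, where $\psi_+$ and $\psi_-$ are the products of $\ddb w$ with the indicator functions of $U$ and of $Q$. The form $\psi_+$ is semipositive, and it is smooth and positive on $U$. So for a large constant $\Lambda>1$ we have $\psi_-+\frac12\Lambda^p(\gamma^p)^*\psi_+\geq0$. The locally finite sum
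\begin{equation*}
F=\sum_{j\in\ZZ}\Lambda^j\,w\circ\gamma^j
\end{equation*}
then satisfies
\begin{equation*}
F>0,\qquad\gamma^*F=\Lambda^{-1}F,\qquad\ddb F\geq\frac12\sum_{j\in\ZZ}\Lambda^j(\gamma^j)^*\psi_+>0.
\end{equation*}
Hence $F^{-1}\ddb F$ is an LCK metric with positive potential on $M$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{tri}}]
Suppose that neither (i) nor (ii) holds. By Theorem~\ref{main}, every Lee class of rank one is resonant. By Lemma~\ref{series}, these classes have algebraic multipliers, and each rational line contains finitely many of them. A non-empty open subset of $H^1(M,\RR)$ meets some rational line in an infinite set. So the set of Lee classes has empty interior, and (iii) holds. The last assertion is Remark~\ref{obstr}.
\end{proof}

\begin{corollary}\label{hopf}
Let $M$ be a compact connected complex manifold of dimension $n\geq3$. The following are equivalent:
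\begin{enumerate}[(a)]
\item $M$ embeds holomorphically in a linear Hopf manifold;
\item $M$ contains no rational curve, and its set of Lee classes has non-empty interior;
\item $M$ contains no rational curve, and admits an LCK metric of rank one with transcendental multiplier.
\end{enumerate}
\end{corollary}

\begin{proof}
By \cite{ov10} and \cite[Theorem~13.22]{ovbook}, condition (a) is equivalent to the existence of an LCK metric with positive potential. So (a) implies (b), by Remark~\ref{obstr}. An open set of Lee classes contains an interval of a rational line, along which the multiplier takes uncountably many values. So (b) implies (c). Finally, (c) implies (a) by Theorem~\ref{main}.
\end{proof}

\begin{remark}
The hypothesis on rational curves can sometimes be read from the topology. A rational curve in an LCK manifold lifts to a sphere of positive $\omega$-area, so there is none when $\pi_2(M)=0$. Thus an aspherical manifold with a non-resonant LCK metric admits one with positive potential. In the other direction, a manifold with positive potential of dimension $n\geq3$ is diffeomorphic to a Vaisman manifold \cite{ov10b}, and so has zero Euler characteristic. Thus a manifold of dimension $n\geq 3$ with a non-resonant LCK metric and non-zero Euler characteristic contains a rational curve.
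\end{remark}

\end{document}
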